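# Non-tempered multiplicity one and higher homology for the Gan–Gross–Prasad triples of real unitary groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beuzart-Plessis proved that a tempered $L$-packet of a real unitary Gan–Gross–Prasad triple has exactly one distinguished member, by establishing an integral formula for the multiplicity. We extend both results beyond tempered representations. We prove that the $L$-packet of every relevant pair of Arthur parameters has exactly one distinguished member. We also prove that the Schwartz homology of every Casselman–Wallach representation is finite-dimensional, that it vanishes in positive degree for standard modules, and that its Euler characteristic is given by the integral formula.

## Introduction

Let $W\subset V$ be complex hermitian spaces such that $W^\perp$ has signature $(r+1,r)$ or $(r,r+1)$. They define a GGP triple $(G,H,\xi)$ with $G=U(V)\times U(W)$ (see §1.2). Representations of reductive groups will be Casselman–Wallach representations, that is, smooth Fréchet representations of moderate growth and finite length. For such a representation $\Pi$ of $G$, put
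$$m(\Pi)=\dim\operatorname{Hom}_H(\Pi,\xi).$$
This is at most $1$ when $\Pi$ is irreducible [SZ], [JSZ].

Varying $W$ among spaces of the same dimension, with $W^\perp$ fixed, gives the pure inner forms $G_\alpha$ of the triple. For a Langlands parameter $\varphi$, let $\mathcal L(\varphi)$ be the disjoint union of its $L$-packets on the groups $G_\alpha$.

The main theorem of [BP] says that, for tempered $\varphi$, exactly one $\Pi\in\mathcal L(\varphi)$ has $m(\Pi)=1$. It is derived there from the formula
$$m(\Pi)=m_{\rm geom}(\Pi):=\lim_{s\to0^+}\int_{\Gamma(G,H)}c_\Pi(x)D^G(x)^{1/2}\Delta(x)^{s-1/2}dx\tag{0.1}$$
for irreducible tempered $\Pi$. The right-hand side is a linear form in the character of $\Pi$, and it makes sense for every $\Pi$ [BP, Proposition 11.2.1]. The distinguished member was identified by He [He] for discrete series and by Xue [X1] for tempered packets. Xue [X2] then proved the conjecture of [GGP1] for all generic packets.

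A non-generic packet may have no distinguished member. Gan, Gross and Prasad [GGP2] proposed a criterion for packets of Arthur type. Write $\nu(z)=z\bar z$, and let $S_a$ be the irreducible $a$-dimensional representation of $SL_2(\mathbb C)$. An Arthur parameter for a unitary group in $n$ variables is an $n$-dimensional sum $\psi=\bigoplus\chi_i\boxtimes S_{a_i}$, conjugate self-dual of sign $(-1)^{n-1}$, where the $\chi_i$ are unitary characters of $\mathbb C^\times$. Its Langlands parameter $\varphi_\psi$ is obtained by replacing $\chi\boxtimes S_a$ with $\chi\nu^{(a-1)/2}+\dots+\chi\nu^{(1-a)/2}$.

Call a pair $(\psi,\psi')$ *relevant* if there is a partial matching between the summands of $\psi$ and those of $\psi'$ such that matched summands have the form $(\chi\boxtimes S_a,\ \chi^{-1}\boxtimes S_{a\pm1})$ and all unmatched summands have $a=1$. Tempered pairs are always relevant.

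**Theorem 1.** *Let $(\psi,\psi')$ be a relevant pair of Arthur parameters for $U(V)$ and $U(W)$. Then exactly one $\Pi\in\mathcal L(\varphi_\psi\times\varphi_{\psi'})$ has $m(\Pi)=1$. It is the member whose Langlands datum has distinguished tempered part.*

This proves, for real unitary groups in every odd codimension, the implication "relevant implies distinguished" of [GGP2, Conjecture 6.1]. The opposite implication is false. The trivial representation of $U(2,1)\times U(2)$ is distinguished, and it lies in the $L$-packet of the non-relevant pair formed by $1\boxtimes S_3$ and a tempered parameter. The $p$-adic version of this example is due to R. Chen, Chong and Wang [CCW].

The proof of Theorem 1 uses the higher multiplicities. Let $B_i(\Pi)$ be the $i$-th Schwartz homology of $H$ with coefficients in $\Pi\otimes\xi^{-1}$. The continuous dual of $B_0(\Pi)$ is $\operatorname{Hom}_H(\Pi,\xi)$.

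**Theorem 2.** *(i) For every $\Pi$, the spaces $B_i(\Pi)$ are finite-dimensional, and $\dim B_0(\Pi)=m(\Pi)$.*

*(ii) If $\Pi$ is a standard module with tempered part $\Pi_0$, then $B_i(\Pi)=0$ for $i>0$ and $m(\Pi)=m(\Pi_0)$.*

In particular the higher homology vanishes for tempered representations. It also vanishes for all members of generic packets, since these are equal to their standard modules (see [X2]).

**Theorem 3.** *For every Casselman–Wallach representation $\Pi$ of $G$,*
$$\sum_i(-1)^i\dim B_i(\Pi)=m_{\rm geom}(\Pi).$$

The alternating sum is necessary. If $r=0$, $U(W)=U(p,q)$ and $\Pi$ is trivial, then $B_*(\Pi)$ is the homology of a Grassmannian. Thus $m_{\rm geom}(\Pi)=\binom{p+q}p$, while $m(\Pi)=1$.

Theorems 2 and 3 are the real unitary case of conjectures of Prasad [P1]. For $p$-adic classical groups these were proved by R. Chen [C] and Prasad [P2]. For general linear groups, the vanishing is due to Chan and Savin [ChS] over $p$-adic fields, and Wu and Zhang [WZ] proved both statements over Archimedean fields. The equality $m(\Pi)=m(\Pi_0)$ goes back to Mœglin and Waldspurger [MW] and, for real generic packets, to [X2]. The $p$-adic analogue of Theorem 1 was recently obtained in [CCW], assuming some expected properties of Arthur packets. For general linear groups see [Ch] and [CC].

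We do not compute $m(\Pi)$, or the individual $B_i(\Pi)$, for an arbitrary irreducible non-generic $\Pi$. Nor do we find a necessary and sufficient condition to replace relevance.

Let us outline the proofs. Mackey theory shows that a sufficiently positive character can be removed from an induced representation without changing $B_*$. The orbit analysis follows [MW] and [X2], and uses the exchange of roots of [GRS]. The boundary terms are killed by an explicit contracting homotopy, whose estimate is related to [BP, Lemma 7.3.1]. This reduces Theorem 2 to discrete series.

For discrete series we show that a nonzero homology group in degree $d\ge1$ would produce one in degree $d+2$. Proving vanishing through such a periodicity is the idea of [C]. Here the periodicity comes from tensoring with the defining representation of $U(V)$. Translation functors were applied to this branching problem, in degree zero, in [HKS].

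For Theorem 1, the overall plan is that of [CCW]. One reduces to summands of size at most two against a tempered representation, and then excludes unwanted constituents by their root numbers. We carry out the last step with the help of Theorem 2.

Section 1 fixes notation and recalls known results. Section 2 contains the homotopy and Section 3 the Mackey theory. Section 4 treats tempered representations. Theorems 2 and 3 are proved in Section 5, and Theorem 1 in Section 6.

## 1. Preliminaries

### 1.1 Induced representations

For a character $\chi$ of $\mathbb C^\times$, put $\chi^c(z)=\chi(\bar z)$ and $\chi^*=(\chi^c)^{-1}$, and define $\operatorname{Re}\chi$ by $|\chi|=\nu^{\operatorname{Re}\chi}$. For $y\in\frac12\mathbb Z$ put $\omega_y(z)=(z/|z|)^{2y}$. For a Lie group $S$ put $\delta_S=|\det\operatorname{Ad}|$.

Let $X=X'\oplus\langle e,f\rangle$ be a hermitian space, with $e,f$ isotropic and orthogonal to $X'$. The stabilizer of $\mathbb Ce$ is $P=(T\times U(X'))\ltimes N_e$, where $t\in T=\mathbb C^\times$ multiplies $e$ by $t$. We have $\delta_P(t)=\nu(t)^{\dim X-1}$. Normalized induction from $P$ is written $\chi\rtimes\sigma$, and its iterates are written $\chi_1\times\dots\times\chi_k\rtimes\sigma$. If $\chi=z^a\bar z^{-b}$ with $a+b\in\mathbb Z$, induction adjoins the entries $a,b$ to the infinitesimal character of $\sigma$.

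**(1.1.1)** The representations $\chi\times\chi'$ and $\chi'\times\chi$ of $GL_2(\mathbb C)$ are irreducible and isomorphic unless $\chi/\chi'=z^a\bar z^b$ with $a,b$ nonzero integers of the same sign. In particular this holds if $|\operatorname{Re}\chi-\operatorname{Re}\chi'|<1$.

A *Langlands datum* $(E;\sigma)$ consists of a multiset $E=\{\theta_1,\dots,\theta_k\}$ with $\operatorname{Re}\theta_1\ge\dots\ge\operatorname{Re}\theta_k>0$ and an irreducible tempered representation $\sigma$. Put
$$I(E;\sigma)=\theta_1\times\dots\times\theta_k\rtimes\sigma,\qquad I^*(E;\sigma)=\theta_1^*\times\dots\times\theta_k^*\rtimes\sigma,\qquad\|E\|^2=\sum(\operatorname{Re}\theta_i)^2.$$
We use the Langlands classification in the following form [BW, Chapter IV, §4].

**(1.1.2)** The standard module $I(E;\sigma)$ has a unique irreducible quotient $L(E;\sigma)$, which is also the unique irreducible submodule of $I^*(E;\sigma)$. Every irreducible representation arises in this way. The modules $I$ and $I^*$ have the same composition factors. Among these, $L(E;\sigma)$ occurs once, and the others are of the form $L(E'';\sigma'')$ with $\|E''\|<\|E\|$.

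Consequently, a nonzero quotient of $I(E;\sigma)$ that embeds in $I^*(E;\sigma)$ is $L(E;\sigma)$.

### 1.2 GGP triples

Choose a basis $z_{-r},\dots,z_r$ of $W^\perp$ with $h(z_i,z_j)=\kappa\delta_{i,-j}$, where $\kappa=\pm1$. Let $N$ be the unipotent radical of the stabilizer in $U(V)$ of the flag $\langle z_r\rangle\subset\dots\subset\langle z_r,\dots,z_1\rangle$, and put $H=U(W)\ltimes N$.

Write $g_{a,b}$ for the coefficient of the basis vector $a$ in $gb$, and put $\psi_0(x)=e^{2\pi i\operatorname{Re}x}$. The character $\xi$ is trivial on $U(W)$ and is given on $N$ by
$$\xi(u)=\psi_0\Big(\sum_{i=0}^{r-1}u_{z_{i+1},z_i}\Big).\tag{1.2.1}$$
Up to conjugacy this is the triple of [BP, §6.2].

Call two hermitian spaces *adjacent* if their values of $p-q$ differ by $\pm1$. The smaller space then embeds in the larger one as above. Adding a hyperbolic plane to either space preserves adjacency. If $\pi$ and $\tau$ are representations of the unitary groups of adjacent spaces, we write $B_i(\pi,\tau)=B_i(\tau,\pi)$ and $m(\pi,\tau)$, without specifying which space is larger.

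### 1.3 Schwartz homology

Let $S$ be a real linear algebraic group, $K$ a maximal compact subgroup, and $F$ a nuclear smooth Fréchet representation of moderate growth. Tensor products are completed. Let $\mathcal H_*(S,F)$ be the Schwartz homology of $F\otimes\delta_S^{-1/2}$. Let $\operatorname{Ind}$ denote Schwartz induction, normalized by half-densities. Since $H$ is unimodular, $B_*(\Pi)=\mathcal H_*(H,\Pi\otimes\xi^{-1})$. We use the following results of Y. Chen and Sun [CS, §§7–8].

**(1.3.1)** $\mathcal H_*(S,F)$ is the homology of the finite complex $(\Lambda^\bullet(\mathfrak s/\mathfrak k)\otimes F\otimes\delta_S^{-1/2})_K$. Short exact sequences give long exact sequences. The space $\mathcal H_0$ is the space of coinvariants, and it is Hausdorff if it is finite-dimensional.

**(1.3.2)** (Shapiro's lemma.) For an algebraic subgroup $R\subset S$, we have $\mathcal H_*(S,F\otimes\operatorname{Ind}_R^SF')\simeq\mathcal H_*(R,F\otimes F')$.

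**(1.3.3)** (Borel's lemma.) Let $Z$ be a closed invariant Nash submanifold of a Nash manifold. The Schwartz sections of an equivariant tempered bundle, modulo the Schwartz sections on the complement of $Z$, have a complete decreasing filtration. Its graded pieces are the Schwartz sections on $Z$ of the bundle tensored with the symmetric powers of the complexified conormal bundle.

If all graded pieces of a complete filtration have zero homology, then so does the filtered representation. Indeed, its complex is the limit of a surjective tower of exact complexes. Tensoring with a nuclear Fréchet space preserves these filtrations.

### 1.4 Tempered representations

Let $X$ have signature $(p,q)$ and dimension $n$. Let $\lambda\in(\mathbb Z+\frac{n-1}2)^n$ be weakly decreasing, and let $\varepsilon$ be a sequence of $p$ signs $+$ and $q$ signs $-$. Denote by $\pi(\lambda,\varepsilon)$ the corresponding discrete series or limit of discrete series of $U(X)$. We recall the following from [KZ], [K, Chapters XII and XIV] and [Vo, Chapter 7].

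**(1.4.1)** $\pi(\lambda,\varepsilon)$ is nonzero if and only if $\varepsilon_i\neq\varepsilon_{i+1}$ whenever $\lambda_i=\lambda_{i+1}$. It is then irreducible and tempered. The discrete series are those with $\lambda$ regular.

**(1.4.2)** For fixed $\varepsilon$, the $\pi(\lambda,\varepsilon)$ are the values of a coherent family at dominant weights. A coherent family that is irreducible at one regular dominant weight is irreducible or zero at every dominant weight.

Let $\mathbf 1_i$ be the $i$-th coordinate vector. For regular $\lambda$, the weights $\lambda+\mathbf 1_i$ are dominant and pairwise non-conjugate, and so are the weights $\lambda-\mathbf 1_i$. Hence
$$\pi(\lambda,\varepsilon)\otimes X=\bigoplus_i\pi(\lambda+\mathbf 1_i,\varepsilon),\qquad\pi(\lambda,\varepsilon)\otimes X^*=\bigoplus_i\pi(\lambda-\mathbf 1_i,\varepsilon).\tag{1.4.3}$$

**(1.4.4)** An irreducible tempered representation is a summand of some $\chi_1\times\dots\times\chi_l\rtimes D$, with the $\chi_j$ unitary and $D$ a discrete series. It is also isomorphic to some $\chi_1\times\dots\times\chi_l\rtimes\pi(\lambda,\varepsilon)$ with the $\chi_j$ unitary.

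We view Langlands parameters as multisets of characters of $\mathbb C^\times$. The parameter of $\pi(\lambda,\varepsilon)$ is $\sum\omega_{\lambda_i}$, and that of $L(E;\sigma)$ is $\varphi(E;\sigma)=E+E^*+\varphi_\sigma$. An $L$-packet is obtained by fixing $E$ and letting $\sigma$ run over a tempered packet. Two further standard properties are needed (see [X1]).

**(1.4.5)** If a tempered parameter $\varphi_\tau$ contains $\chi+\chi^*$, then $\tau$ is a summand of $\chi\rtimes\tau_1$, where $\tau_1$ is irreducible tempered with parameter $\varphi_\tau-\chi-\chi^*$. If $\sigma$ is an irreducible tempered representation of $U(X)$ and $y\in\mathbb Z+\frac n2$, then $\omega_y\rtimes\sigma$ is irreducible.

## 2. A vanishing lemma

### 2.1 Growth of matrix coefficients

Fix a maximal compact subgroup $K\subset U(X)$ and a $K$-invariant positive form on $X$. Let $\|g\|$ be the operator norm of $g$ on the exterior algebra $\Lambda X$, and let $\Xi$ be Harish-Chandra's function. We say that $\pi$ has *growth* $\le s$, where $s\ge0$, if there are continuous seminorms $p,p^\vee$ on $\pi$ and its contragredient such that
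$$|\langle\pi(g)v,v^\vee\rangle|\le p(v)\,p^\vee(v^\vee)\,\Xi(g)\,\|g\|^{2s}.$$
Growth $<s$ means growth $\le s'$ for some $s'<s$. Every representation has finite growth, and a growth bound passes to subquotients. Irreducible tempered representations have growth $\le0$ by [BP, (2.2.6)].

**Lemma 2.1.1.** *If $\sigma$ has growth $\le s$ and $|\operatorname{Re}\chi|\le s$, then $\chi\rtimes\sigma$ has growth $\le s$.*

*Proof.* Choose the positive form so that $e$, $f$ and $X'$ are mutually orthogonal. A matrix coefficient of $\chi\rtimes\sigma$ is $\int_K\langle\phi(kg),\phi^\vee(k)\rangle dk$. Write $kg=(t,m)uk'$ with $u\in N_e$ and $k'\in K$. On $\Lambda X$, the operator $(t,m)$ is the block diagonal part of $(t,m)u$. Hence
$$\max(|t|,|t|^{-1})\,\|m\|=\|(t,m)\|\le\|g\|.$$
The integrand is therefore at most
$$\sup_Kp(\phi)\cdot\sup_Kp^\vee(\phi^\vee)\cdot\|g\|^{2s}\,\delta_P(t)^{1/2}\,\Xi^{U(X')}(m).$$
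The product of the last two factors has integral $\Xi(g)$ over $K$ [BP, Proposition 1.5.1(iii)]. ∎

### 2.2 A contracting homotopy

**Lemma 2.2.1.** *Let $\pi$ be a representation of $U(X)$ of growth $\le s$. Let $S=(T\times S')\ltimes N_e$, where $S'$ is an algebraic subgroup of $U(X')$, and let $F$ be a representation of $S'$ as in §1.3. If $\operatorname{Re}\chi>s$, then $\mathcal H_*(S,\pi\otimes(\chi\boxtimes F))=0$.*

*Proof.* Let $a_u=\exp(uY)\in T$ be the scalar $e^{-u}$, and put $R=\exp(\mathbb RY)N_e$. This is a normal subgroup of $S$, and $\delta_S=\delta_P$ on $R$. Let $(C,\partial)$ be the Koszul complex $\Lambda^\bullet\mathfrak r\otimes\pi\otimes\chi\delta_P^{-1/2}$.

It suffices to find a continuous contracting homotopy of $C$. Indeed, $C\otimes F$ is then exact. Filter the complex (1.3.1) by the number of factors outside $\mathfrak r$. Each graded piece is obtained from $C\otimes F$ by tensoring with a finite-dimensional space and taking coinvariants under a compact group, so it is exact.

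The group $R$ acts on $C$ by chain maps $c(x)$. The derivative of this action along $Y'\in\mathfrak r$ is $\partial\iota(Y')+\iota(Y')\partial$, where $\iota(Y')$ is, up to sign, exterior multiplication by $Y'$. Fix $\phi\in C_c^\infty(N_e)$ of integral $1$. Integrating this formula along one-parameter subgroups shows that $\Phi=\int\phi(x)c(x)dx$ is continuously homotopic to the identity. We claim:

**(2.2.1)** There is $\gamma>0$ such that the operators $e^{\gamma u}\Phi\,c(a_u)$, $u\ge0$, are equicontinuous on $C$.

Granting this, $Q=\int_0^\infty\Phi\,c(a_u)du$ is a continuous chain map, and
$$-\Phi=\int_0^\infty\frac d{du}\Phi\,c(a_u)\,du=\partial\,Q\iota(Y)+Q\iota(Y)\,\partial.$$
So the identity is continuously homotopic to zero.

We prove (2.2.1). For $u\ge0$, the operators $\operatorname{Ad}(a_u)$ are bounded on $\Lambda\mathfrak r$. We have $\|a_u\|=e^u$, and $\Xi(a_u)\ll\delta_P(a_u)^{1/2}(1+u)^d$ for some $d$ [BP, Proposition 1.5.1(i)]. Since $\operatorname{Re}\chi>s$, the function $|\chi\delta_P^{-1/2}(a_u)|\,\Xi(a_u)\|a_u\|^{2s}$ decays exponentially. It is therefore enough to show the following. For $\phi'\in C_c^\infty(N_e)$ and a continuous seminorm $q$ on $\pi$, there is a continuous seminorm $q'$ with
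$$q(\pi(\phi')\pi(a_u)v)\le q'(v)\,\Xi(a_u)\|a_u\|^{2s}\qquad(u\ge0).\tag{2.2.2}$$

Let $\bar{\mathfrak p}$ be the opposite parabolic subalgebra, and let $Z\in\mathcal U(\mathfrak g)$, where $\mathfrak g$ is the Lie algebra of $U(X)$. For $x\in N_e$, expand $\operatorname{Ad}(x^{-1})Z$ in $\mathcal U(\mathfrak n_e)\mathcal U(\bar{\mathfrak p})$ and integrate by parts in $x$. This gives a finite sum
$$\pi(Z)\pi(\phi')\pi(a_u)=\sum_j\pi(\phi_j)\,\pi(a_u)\,\pi(\operatorname{Ad}(a_u^{-1})Z_j),$$
with $Z_j\in\mathcal U(\bar{\mathfrak p})$ and $\operatorname{supp}\phi_j\subset\operatorname{supp}\phi'$. The elements $\operatorname{Ad}(a_u^{-1})Z_j$ stay bounded for $u\geq0$. Hence
$$|\langle\pi(Z)\pi(\phi')\pi(a_u)v,v^\vee\rangle|\le q_Z(v)\,p_1^\vee(v^\vee)\,\Xi(a_u)\|a_u\|^{2s}.$$
Here $q_Z$ is a continuous seminorm, and $p_1^\vee(v^\vee)=\sup_{x\in\operatorname{supp}\phi'}p^\vee(\pi^\vee(x^{-1})v^\vee)$ does not depend on $Z$.

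Realize $\pi$ as the smooth vectors of a Hilbert representation that is unitary on $K$. The topologies of $\pi$ and $\pi^\vee$ are defined by the norms $\|\Delta_K^j\cdot\|$, where $\Delta_K\ge1$ is the shifted Laplacian of $K$ [BK]. Choose $l$ with $p_1^\vee\ll\|\Delta_K^l\cdot\|$, and take $Z=\Delta_K^{j+l}$. By duality we obtain (2.2.2) for $q=\|\Delta_K^j\cdot\|$, for every $j$. ∎

## 3. Homology and parabolic induction

### 3.1 Induction on the larger group, in codimension one

**Proposition 3.1.1.** *Let $V=W\oplus\mathbb Cz_0$, let $\chi\rtimes\sigma$ be a representation of $U(V)$, and let $\tau$ be a representation of $U(W)$ of growth $<\operatorname{Re}\chi+\frac12$. Then $B_*(\chi\rtimes\sigma,\tau)\simeq B_*(\sigma,\tau)$.*

*Proof.* View $\chi\rtimes\sigma$ as the sections of a bundle on the variety of isotropic lines in $V$. By Witt's theorem, the lines not contained in $W$ form one open $U(W)$-orbit. It has a representative $\mathbb C(z_0+w)$ with $w\in W$, whose stabilizer is $U(V')$ with $V'=\langle z_0,w\rangle^\perp$. The Schwartz sections on this orbit form $\operatorname{Ind}_{U(V')}^{U(W)}\sigma$. By (1.3.2) they contribute $B_*(\sigma,\tau)$.

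The complement $Z$ is empty, or else it is the orbit of a line $\mathbb Ce\subset W$, with stabilizer $P_W=(T\times U(W'))\ltimes N_e$. It is cut out transversally by the invariant section $h(z_0,\cdot)$ of the dual tautological bundle. So $P_W$ acts on the complexified conormal space by the characters $t$ and $\bar t$. Also, the modulus character of the stabilizer of $\mathbb Ce$ in $U(V)$ restricts to $\nu\delta_{P_W}$. The graded pieces in (1.3.3) are therefore sums of
$$\operatorname{Ind}_{P_W}^{U(W)}\big(\chi\nu^{1/2}t^i\bar t^{\,j}\boxtimes\sigma|_{U(W')}\big),\qquad i,j\ge0.$$
After tensoring with $\tau$, each has zero homology by (1.3.2) and Lemma 2.2.1. ∎

### 3.2 Induction on the smaller group

Now let $r$ be arbitrary. Suppose $W=W'\oplus\langle e,f\rangle$, and put $V'=\langle e,f\rangle^\perp\subset V$.

**Proposition 3.2.1.** *Let $\pi$ and $\tau$ be representations of $U(V)$ and $U(W')$, and let $\chi$ be a character.*

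*(i) If $\pi$ has growth $<\operatorname{Re}\chi+\frac12$, then $B_*(\pi,\chi\rtimes\tau)\simeq B_*(\pi,\tau)$.*

*(ii) Let $\pi_1$ be a representation of $U(V')$, and let $j:\pi\to(\chi\nu^{1/2})^{-1}\rtimes\pi_1$ be a morphism such that $v\mapsto j(v)(1)$ has dense image in $\pi_1$. Then $\dim B_0(\pi,\chi\rtimes\tau)\ge m(\pi_1,\tau)$.*

*Proof.* Put $X=\langle e,z_1,\dots,z_r\rangle$, so that $X^\perp/X=W'\oplus\mathbb Cz_0$. Let $Q\subset U(V)$ consist of the elements that preserve $X$ and fix $z_0$ modulo $X$. It acts on $X^\perp/X$ through $U(W')$, so $F=\pi\otimes\tau$ is a representation of $Q$. Restriction to $X\oplus\mathbb Cz_0$ maps $Q$ onto the mirabolic group $GL(X)\ltimes X$.

For $0\le k\le r$, let $U_k\subset Q$ be the inverse image of the upper unitriangular group for the ordered basis
$$z_r,\dots,z_{k+1},\ e,\ z_k,\dots,z_0.$$
Put
$$J_k=T\ltimes U_k,\qquad S_k=T\ltimes\{u\in U_k:u_{e,z_k}=0\}.$$
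Formula (1.2.1) defines a character $\xi$ of $S_k$ that is trivial on $T$. Regard $\chi$ as a character of $J_k$.

An element of $Q$ that fixes $e,z_0,\dots,z_r$ lies in $P_WN$, and $P_WN$ has the same image as $S_0$ in the mirabolic group. Hence $S_0=P_WN$. By (1.3.2),
$$B_*(\pi,\chi\rtimes\tau)=\mathcal H_*(S_0,F\otimes\chi\xi^{-1}).$$

Let $k<r$. Then $S_{k+1}=T\ltimes\{u\in U_k:u_{z_{k+1},e}=0\}$ is also a subgroup of $J_k$. The map
$$u\mapsto(x,y,c)=\Big(u_{z_{k+1},e},\ u_{e,z_k},\ \sum_iu_{z_{i+1},z_i}\Big)$$
is a homomorphism from $U_k$ onto the Heisenberg group with law $(x,y,c)(x',y',c')=(x+x',y+y',c+c'+xy')$. An element $t\in T$ acts on this group by $(x,y,c)\mapsto(t^{-1}x,ty,c)$.

The subgroups $S_k$ and $S_{k+1}$ are defined by $y=0$ and by $x=0$. So $\operatorname{Ind}_{S_k}^{J_k}(\chi\xi^{-1})$ and $\operatorname{Ind}_{S_{k+1}}^{J_k}(\chi\xi^{-1})$ are the two Schrödinger models on $\mathcal S(\mathbb C)$. In each, $T$ acts by $\chi$ times a unitary dilation, and the Fourier transform intertwines them. Applying (1.3.2) twice for each $k$, and once more at the end, we get
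$$B_*(\pi,\chi\rtimes\tau)\simeq\mathcal H_*\big(J_r,\ F\otimes\operatorname{Ind}_{S_r}^{J_r}(\chi\xi^{-1})\big).$$

The group $U_r$ is the subgroup $H^+$ of the GGP triple of $(W',V)$, for the flag beginning with $e,z_r,\dots$. Formula (1.2.1) defines a character $\xi$ on all of $J_r$, and the character of this triple is $\xi^+(u)=\xi(u)\psi_0(u_{e,z_r})$. Moreover $J_r=(T\times H')\ltimes N_e$, where $H'$ is the subgroup of the triple of $(W',V')$ and $N_e\subset U(V)$. The character $\xi$ is trivial on $N_e$ and is the GGP character on $H'$.

After a Fourier transform, $\operatorname{Ind}_{S_r}^{J_r}(\chi\xi^{-1})$ becomes $\chi\xi^{-1}\otimes\mathcal S(\mathbb C)$, with
$$(u\phi)(\eta)=\psi_0(-\eta\,u_{e,z_r})\phi(\eta),\qquad(t\phi)(\eta)=\nu(t)^{1/2}\phi(t\eta).$$
The submodule given by $\mathcal S(\mathbb C^\times)$ is $\operatorname{Ind}_{H^+}^{J_r}((\xi^+)^{-1})$, and it contributes $B_*(\pi,\tau)$. The quotient is the space of Taylor series at $0$. It has a complete filtration by the characters $\chi\nu^{1/2}t^i\bar t^{\,j}\xi^{-1}$, $i,j\ge0$. Under the hypothesis of (i), these contribute nothing, by Lemma 2.2.1. This proves (i).

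In all cases, evaluation at $\eta=0$ gives a surjection
$$B_0(\pi,\chi\rtimes\tau)\to\mathcal H_0(J_r,F\otimes\chi\nu^{1/2}\xi^{-1}).$$
In the situation of (ii), each $\ell\in\operatorname{Hom}_{H'}(\pi_1\otimes\tau,\xi)$ defines a linear form $v\otimes w\mapsto\ell(j(v)(1)\otimes w)$ on the target. By density, this form is nonzero if $\ell\ne0$. This proves (ii). ∎

### 3.3 Removing a character

**Proposition 3.3.1.** *Let $\sigma$ and $\tau$ be representations attached to adjacent spaces, and let $a=\operatorname{Re}\chi\ge0$. If $\tau$ has growth $<a+\frac12$ and $\sigma$ has growth $\le a+\frac12$, then*
$$B_*(\chi\rtimes\sigma,\tau)\simeq B_*(\sigma,\tau).$$

*Proof.* If $\chi\rtimes\sigma$ belongs to the smaller space, apply Proposition 3.2.1(i). Otherwise let the codimension be $2r+1$. For $r=0$, apply Proposition 3.1.1.

Let $r\ge1$. Choose $\chi'$ with $\operatorname{Re}\chi'=a+\frac14$, and put $\tau_j=\chi'\times\dots\times\chi'\rtimes\tau$ with $j$ factors. By Lemma 2.1.1, $\tau_j$ has growth $<a+\frac12$, while $\sigma$ and $\chi\rtimes\sigma$ have growth $<\operatorname{Re}\chi'+\frac12$. Thus
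$$B_*(\chi\rtimes\sigma,\tau)\simeq B_*(\chi\rtimes\sigma,\tau_r)\simeq B_*(\sigma,\tau_r)\simeq B_*(\sigma,\tau_{r-1})\simeq B_*(\sigma,\tau).$$
The two outer isomorphisms come from Proposition 3.2.1(i), and the two middle ones from Proposition 3.1.1. ∎

**Corollary 3.3.2.** *Let $\sigma,\sigma'$ be irreducible tempered. Let $(\chi_i)$ and $(\chi'_j)$ be sequences of characters whose real parts are non-negative and weakly decreasing. Then*
$$B_*(\chi_1\times\dots\times\chi_k\rtimes\sigma,\ \chi'_1\times\dots\times\chi'_l\rtimes\sigma')\simeq B_*(\sigma,\sigma').$$

*Proof.* At each step, remove whichever of the two leading characters has the larger real part. Lemma 2.1.1 gives the hypotheses of Proposition 3.3.1. ∎

## 4. Tempered representations

### 4.1 Some small standard modules

Let $X=X'\oplus\langle e,f\rangle$ have dimension $n$, and put $\rho=(\frac{n-1}2,\dots,\frac{1-n}2)$. Fix $1\le k<n$. For a weight $\lambda$, let $\lambda^{(k)}$ be $\lambda$ with its entries $k$ and $k+1$ deleted. Put $x=\rho_{k+1}$ and $\theta=\omega_{x+1/2}\nu^{1/2}$, so that $\theta=z\omega_x$ and $\theta^*=\bar z^{-1}\omega_x$. For a discrete series $D_1$ of $U(X')$ with infinitesimal character $\rho^{(k)}$, put
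$$I_0=\omega_x\rtimes D_1,\qquad I=\theta\rtimes D_1,\qquad I^*=\theta^*\rtimes D_1,\qquad L=L(\theta;D_1).$$

**Lemma 4.1.1.** *(i) There is a direct summand $\mathcal E$ of $I_0\otimes X$ and an exact sequence $0\to I\to\mathcal E\to I^*\to0$.*

*(ii) The composition factors of $I$ other than $L$ are discrete series $\pi(\rho,\varepsilon)$ with $\varepsilon_k\ne\varepsilon_{k+1}$.*

*(iii) If $\varepsilon_k\ne\varepsilon_{k+1}$, then for a suitable $D_1$ the representation $\pi(\rho,\varepsilon)$ is a submodule of $I$ and a quotient of $\mathcal E$.*

*Proof.* (i) The filtration $\mathbb Ce\subset e^\perp\subset X$ gives a filtration of $I_0\otimes X$ with successive pieces $I$, $\omega_x\rtimes(D_1\otimes X')$ and $I^*$. Every infinitesimal character in the middle piece contains $x$ twice. Take for $\mathcal E$ the component with generalized infinitesimal character $\rho$.

(ii) Consider a Langlands datum with infinitesimal character $\rho$. Each of its characters is $z^a\bar z^{-b}$ with $a,b$ distinct entries of $\rho$, and so has real part at least $\frac12$. By (1.1.2), the factors of $I$ other than $L$ are therefore tempered. By (1.4.4) they are discrete series, since $\rho$ is real and regular.

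The kernel of $I\to L$ thus has square-integrable matrix coefficients, so it is semisimple. If $D=\pi(\rho,\varepsilon)$ is one of its summands, then $D\subset I_0\otimes X$ gives a nonzero map $D\otimes X^*\to I_0$. By (1.4.3), $\pi(\rho-\mathbf 1_k,\varepsilon)\neq0$. By (1.4.1), $\varepsilon_k\ne\varepsilon_{k+1}$.

(iii) Let $D=\pi(\rho,\varepsilon)$. The summand $\pi(\rho-\mathbf 1_k,\varepsilon)$ of $D\otimes X^*$ is nonzero and tempered, and $x$ is the only repeated entry of its infinitesimal character. By (1.4.4) it is a summand of $I_0$ for some $D_1$. So there are nonzero maps in both directions between $D\otimes X^*$ and $I_0$. By adjunction, $D$ is both a submodule and a quotient of $\mathcal E$. Finally $D$ does not embed in $I^*$, by (1.1.2), so it lies in $I$. ∎

### 4.2 Acyclicity

Call a pair $(\pi,\tau)$ *acyclic* if $B_0(\pi,\tau)$ is finite-dimensional and $B_i(\pi,\tau)=0$ for $i>0$. This property passes to direct summands and to extensions.

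**Theorem 4.2.1.** *Every pair of irreducible tempered representations of $U(V)$ and $U(W)$ is acyclic.*

*Proof.* We use induction on $\dim V+\dim W$. If $U(V)$ is compact, then $H$ is compact and the representations are finite-dimensional, so the claim holds. Assume that $U(V)$ is not compact.

Call a representation $\pi$ of $U(V)$ *good* if $(\pi,\tau)$ is acyclic for every irreducible tempered $\tau$. Corollary 3.3.2, (1.4.4) and the induction hypothesis give the following.

**(4.2.1)** A pair of irreducible tempered representations is acyclic if one of them is not a discrete series. If $\operatorname{Re}\chi\ge0$ and $D_1$ is a discrete series, then $\chi\rtimes D_1$ is good.

As a representation of $H$, the space $V$ has a filtration whose graded pieces are trivial representations and one copy of $W$. If $\tau$ is a discrete series, then $\tau\otimes W$ and $\tau\otimes W^*$ are sums of irreducible tempered representations, by (1.4.3). Hence:

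**(4.2.2)** If $\pi$ is good and $\tau$ is a discrete series, then $(\pi\otimes V,\tau)$ and $(\pi\otimes V^*,\tau)$ are acyclic.

By (1.4.3), (4.2.1) and (4.2.2), goodness passes from a discrete series $\pi(\lambda,\varepsilon)$ to any discrete series $\pi(\lambda\pm\mathbf 1_i,\varepsilon)$. Such steps connect $\rho$ to every regular dominant $\lambda$. So it remains to prove that $(D,\tau)$ is acyclic when $D=\pi(\rho,\varepsilon)$ and $\tau$ is a discrete series. Fix $\tau$ and omit it from the notation.

Since $U(V)$ is not compact, we have $\varepsilon_k\ne\varepsilon_{k+1}$ for some $k$. Take $I,I^*,L,\mathcal E$ attached to $D$ by Lemma 4.1.1(iii). The modules $I$ and $I_0$ are good by (4.2.1), so $(\mathcal E,\tau)$ is acyclic by (4.2.2). As $D$ is a quotient of $\mathcal E$, the space $B_0(D)$ is finite-dimensional. The exact sequence of Lemma 4.1.1(i) also gives
$$B_i(I)=0\quad(i\ge1),\qquad B_i(I^*)=0\quad(i\ge2).\tag{4.2.3}$$

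Suppose that some $\pi(\rho,\varepsilon)$ has homology in positive degree. Let $d\ge1$ be the largest such degree over all $\varepsilon$, and choose $D$ with $B_d(D)\ne0$. Consider
$$0\to A\to I\to L\to0,\qquad0\to L\to I^*\to A^*\to0.$$
We have $D\subset A$. By Lemma 4.1.1(ii) and the choice of $d$, both $A/D$ and $A^*$ have no homology in degrees above $d$. Using (4.2.3), we obtain
$$0\ne B_d(D)\hookrightarrow B_d(A)\simeq B_{d+1}(L)\simeq B_{d+2}(A^*)=0.$$
This is a contradiction. ∎

## 5. Proof of Theorems 2 and 3

Let $\Pi=I(E;\sigma)\boxtimes I(E';\sigma')$ be a standard module, with tempered part $\Pi_0=\sigma\boxtimes\sigma'$. By Corollary 3.3.2 and Theorem 4.2.1, $B_i(\Pi)=0$ for $i>0$, and $B_0(\Pi)\simeq B_0(\Pi_0)$ is finite-dimensional. By (1.3.1) these two spaces have dimensions $m(\Pi)$ and $m(\Pi_0)$. This proves Theorem 2(ii).

Only finitely many irreducible representations have a given infinitesimal character. So (1.1.2), the long exact sequence and induction on $\|E\|^2+\|E'\|^2$ show that every irreducible representation has finite-dimensional homology. The same then holds in finite length. This proves Theorem 2(i).

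Both sides of Theorem 3 are now additive on the Grothendieck group, which is spanned by standard modules. For a standard module $\Pi$, the left-hand side is $m(\Pi_0)$. This equals $m_{\rm geom}(\Pi_0)$ by (0.1), applied to the triple of $\Pi_0$.

For the right-hand side we use [BP, Lemma 11.3.1]. It states that a quasi-character induced from $\theta^{GL}\otimes\tilde\theta$, on a Levi subgroup $L^{GL}\times\tilde G$, has geometric multiplicity $c_{\theta^{GL}}(1)\,m^{\tilde G}_{\rm geom}(\tilde\theta)$. In our case $L^{GL}$ is a product of copies of $\mathbb C^\times$ and $\theta^{GL}$ is a character, so $c_{\theta^{GL}}(1)=1$. Hence $m_{\rm geom}(\Pi)=m_{\rm geom}(\Pi_0)$, and Theorem 3 follows. ∎

From now on we identify $m$ with $\dim B_0$. In particular, the isomorphisms of Section 3 give equalities of multiplicities.

## 6. Packets of Arthur type

### 6.1 A one-sided statement

Put $\theta^\flat=\theta^c\nu^{-1/2}$. Consider a Langlands datum $(E;\sigma)$ for a space of dimension $n$. Say that $E$ is *balanced* if its real parts lie in $\frac12\mathbb Z$, and its part of real part $\frac12$ is a union of

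- pairs $\{\chi\nu^{1/2},\chi^*\nu^{1/2}\}$ with $\chi$ unitary, and
- pairwise distinct characters $\omega_y\nu^{1/2}$ with $y\in\mathbb Z+\frac n2$.

**Proposition 6.1.1.** *Let $(E;\sigma)$ and $(E';\sigma')$ be Langlands data for adjacent spaces. Assume that $E$ is balanced and that $E^\flat\subset\varphi(E';\sigma')$ as multisets. Then*
$$m(L(E;\sigma),I(E';\sigma'))=m(\sigma,\sigma').$$

*Proof of Theorem 1, assuming the proposition.* The members of the packet are the representations $L(E;\sigma)\boxtimes L(E';\sigma')$. Here $E,E'$ are fixed, and $\sigma\boxtimes\sigma'$ runs over a tempered packet on the pure inner forms of a smaller triple. By Theorem 2(ii), such a member has multiplicity at most $m(\sigma,\sigma')$. By [BP, Theorem 1], exactly one pair has $m(\sigma,\sigma')=1$. Fix that pair.

The multiset of summands of $\psi$ is stable under $\chi\mapsto\chi^*$. A summand $\omega_y\boxtimes S_a$ has even multiplicity unless $y+\frac{a-1}2\in\mathbb Z+\frac{n-1}2$. Hence $E$ is balanced, and so is $E'$.

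Since $\psi'$ is also stable under $\chi\mapsto\chi^*$, we may replace $\chi^{-1}$ by $\chi^c$ in the definition of relevance. If $\chi\nu^j$ with $j>0$ comes from $\chi\boxtimes S_a$, then $\chi^c\nu^{j-1/2}$ occurs in the matched summand $\chi^c\boxtimes S_{a\pm1}$. Thus $E^\flat\subset\varphi(E';\sigma')$, and by symmetry $E'^\flat\subset\varphi(E;\sigma)$.

By Theorem 2(ii), $I(E;\sigma)\boxtimes I(E';\sigma')$ carries a nonzero equivariant linear form $\ell$, unique up to a scalar. Apply the proposition on each side. By uniqueness, $\ell$ factors both through $L(E;\sigma)\boxtimes I(E';\sigma')$ and through $I(E;\sigma)\boxtimes L(E';\sigma')$. It therefore factors through $L(E;\sigma)\boxtimes L(E';\sigma')$. ∎

### 6.2 An inequality

**Lemma 6.2.1.** *Let $\pi_1$ be a nonzero quotient of a standard module, with irreducible quotient $L_1$. Let $j:\pi\to\theta^*\rtimes\pi_1$ be a morphism whose composite with $\theta^*\rtimes\pi_1\to\theta^*\rtimes L_1$ is nonzero. Then, for every $\tau_1$ attached to a space adjacent to that of $\pi_1$,*
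$$m(\pi,\theta^\flat\rtimes\tau_1)\ge m(\pi_1,\tau_1).$$

*Proof.* The closure of the image of $v\mapsto j(v)(1)$ is a subrepresentation of $\pi_1$ that maps nontrivially to $L_1$. It is therefore all of $\pi_1$. Since $(\theta^\flat\nu^{1/2})^{-1}=\theta^*$, Proposition 3.2.1(ii) proves the lemma when $\pi$ belongs to the larger space.

Otherwise take $\chi=\nu^u$ with $u$ large and outside a countable set. The standard intertwining operators then give $\chi\times\theta^*\simeq\theta^*\times\chi$ and $\chi\rtimes L_1\simeq\chi^*\rtimes L_1$. By (1.1.2), $\chi\rtimes L_1$ is irreducible. So the hypotheses hold for $\chi\rtimes\pi$, $\chi\rtimes\pi_1$ and $\chi\rtimes L_1$. Both multiplicities are unchanged, by Proposition 3.3.1. After finitely many such steps we are in the first case. ∎

### 6.3 Characters of real part one half

**Lemma 6.3.1.** *Let $E$ be balanced, with all real parts equal to $\frac12$.*

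*(i) $L(E;\sigma)$ is unitary.*

*(ii) Let $\{\theta,\theta_2\}=\{\chi\nu^{1/2},\chi^*\nu^{1/2}\}$ be one of the pairs in $E$, and put $L_2=L(E-\theta-\theta_2;\sigma)$. Then there is a morphism $j:L(E;\sigma)\to\theta^*\rtimes(\theta_2\rtimes L_2)$ satisfying the hypothesis of Lemma 6.2.1.*

*Proof.* We use induction on the number of pairs. Suppose first that there is none, so that $E=\{\omega_{y_i}\nu^{1/2}\}_{i\le k}$. Put $I_s=\omega_{y_1}\nu^s\times\dots\times\omega_{y_k}\nu^s\rtimes\sigma$. By (1.4.5), $I_0$ is irreducible.

Let $0<s<\frac12$. The entries $y_i\pm s$ are the only entries of the infinitesimal character of $I_s$ whose real part is outside $\frac12\mathbb Z$. In the Langlands datum of a constituent, they must therefore form characters $z^a\bar z^{-b}$ with $\{a,b\}=\{y_i+s,\ y_{w(i)}-s\}$, for some permutation $w$. The squared norm of that datum is at least
$$\tfrac14\sum_i(y_i-y_{w(i)}+2s)^2=\tfrac14\sum_i(y_i-y_{w(i)})^2+ks^2\ \ge\ ks^2.$$
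So $I_s$ is irreducible by (1.1.2). It is hermitian because it has the same character as $I_{-s}$. The usual deformation of the hermitian form from $s=0$ shows that $I_s$ is unitary for $s<\frac12$, and that the Langlands quotient at $s=\frac12$ is unitary [K, Chapter XVI].

Now let $\{\theta,\theta_2\}$ be a pair, and put $L_1=L(E-\theta;\sigma)$. By induction $L_2$ is unitary. Hence $\mathcal X=(\chi^*\circ\det_{GL_2})\rtimes L_2$ is unitary, and so semisimple. It is a submodule of
$$\chi^*\nu^{-1/2}\times\chi^*\nu^{1/2}\rtimes L_2=\theta^*\rtimes(\theta_2\rtimes L_2).$$
Evaluation at $1$ maps $\mathcal X$ onto $\theta_2\rtimes L_2$, because it is restriction of sections to the closed submanifold of isotropic planes containing $e$. Thus some irreducible summand of $\mathcal X$ maps nontrivially to $\theta^*\rtimes L_1\subset I^*(E;\sigma)$. By (1.1.2), that summand is $L(E;\sigma)$. This proves both assertions. ∎

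We next need one consequence of the tempered GGP conjecture, proved in [X1]. The character of the component group attached to $\pi(\lambda,\varepsilon)$ takes the value $\pm(-1)^i\varepsilon_i$ on the generator corresponding to $\omega_{\lambda_i}$. If $\tau$ is irreducible tempered and $m(\pi(\lambda,\varepsilon),\tau)\neq0$, this value is the root number of $\omega_{\lambda_i}\otimes\varphi_\tau$. Both statements hold up to a sign independent of $i$.

With a suitable additive character trivial on $\mathbb R$, the root number of $\omega_u$ is the sign of $u$ for $u\in\mathbb Z+\frac12$, and that of $\chi+\chi^*$ is $1$. Comparing the indices $k$ and $k+1$ gives:

**(6.3.1)** If $(\lambda_k,\lambda_{k+1})=(y+\frac12,y-\frac12)$, $\varepsilon_k\ne\varepsilon_{k+1}$, and $\omega_{-y}$ has odd multiplicity in $\varphi_\tau$, then $m(\pi(\lambda,\varepsilon),\tau)=0$.

**Lemma 6.3.2.** *Let $\sigma$ and $\tau$ be irreducible tempered representations attached to adjacent spaces, the first of dimension $n$. Let $E=\{\theta_1,\dots,\theta_k\}$, where $\theta_i=\omega_{y_i}\nu^{1/2}$ and the $y_i\in\mathbb Z+\frac n2$ are distinct. Assume that each $\omega_{-y_i}$ has multiplicity one in $\varphi_\tau$. Then $m(L(E;\sigma),\tau)=m(\sigma,\tau)$.*

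*Proof.* Write $\sigma=\chi_1\times\dots\times\chi_l\rtimes\pi(\mu,\varepsilon')$ as in (1.4.4). By (1.1.1), the module $\chi_1\times\dots\times\chi_l\rtimes L(E;\pi(\mu,\varepsilon'))$ is a quotient of $I(E;\sigma)$ and a submodule of $I^*(E;\sigma)$. So it is $L(E;\sigma)$. By Proposition 3.3.1 we may remove the $\chi_j$ from both sides of the desired equality. Assume then that $\sigma=\pi(\mu,\varepsilon')$. We first show:

**(6.3.2)** For $\theta=\omega_y\nu^{1/2}\in E$, every composition factor $A\ne L(\theta;\sigma)$ of $\theta\rtimes\sigma$ is a discrete series or a limit of discrete series, and $B_*(A,\tau)=0$.

Insert $y+\frac12,\ y-\frac12$ in $\mu$, at consecutive positions $b,b+1$, to obtain a weakly decreasing weight $\lambda$. Let $\Theta$ be the coherent family containing $\sigma$. The virtual representations $z^{\lambda'_b}\bar z^{-\lambda'_{b+1}}\rtimes\Theta(\lambda'^{(b)})$ form a coherent family in $\lambda'$. Its value at $\lambda$ is $\theta\rtimes\sigma$, and its value at $\rho$ is a module $I$ as in §4.1.

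By Lemma 4.1.1(ii) and (1.4.2), the class of $\theta\rtimes\sigma$ is a sum of representations $\pi(\lambda,\varepsilon)$ with $\varepsilon_b\ne\varepsilon_{b+1}$, and of at most one further irreducible representation. The latter must be $L(\theta;\sigma)$, which is not tempered. Now (6.3.1) and Theorem 4.2.1 give (6.3.2).

We prove the following by induction on $k$, simultaneously for all $\sigma$ of the form $\pi(\mu,\varepsilon')$.

**(6.3.3)** For any choice of $\theta'_i\in\{\theta_i,\theta_i^*\}$, there is a morphism $I(E;\sigma)\to\theta'_1\times\dots\times\theta'_k\rtimes\sigma$ that induces an isomorphism on $B_*(\cdot,\tau)$.

By (1.1.1), the $\theta_i'$ can be permuted freely. Indeed, for $i\ne j$ we have $\theta_i/\theta_j^*=z^{1+d}\bar z^{1-d}$ with $d=y_i-y_j$ a nonzero integer. So it suffices to treat the morphism obtained from the intertwining operator $\theta_k\rtimes\sigma\to\theta_k^*\rtimes\sigma$ by inducing with $\theta'_1,\dots,\theta'_{k-1}$.

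The kernel and cokernel of this morphism are filtered by modules $\theta'_1\times\dots\times\theta'_{k-1}\rtimes A$, with $A$ as in (6.3.2). By the induction hypothesis and Corollary 3.3.2, each of these has homology $B_*(A,\tau)=0$. This proves (6.3.3).

Take all $\theta_i'=\theta_i^*$. The resulting morphism $I(E;\sigma)\to I^*(E;\sigma)$ factors through $L(E;\sigma)$ and is bijective on $B_0$. So the surjection $B_0(I(E;\sigma),\tau)\to B_0(L(E;\sigma),\tau)$ is injective. Theorem 2(ii) finishes the proof. ∎

### 6.4 Proof of Proposition 6.1.1

Put $L=L(E;\sigma)$. The inequality $\le$ follows from Theorem 2(ii). So we may assume that $m(\sigma,\sigma')=1$, and we must show that $m(L,I(E';\sigma'))\ge1$. We use induction on the cardinality of $E$. For empty $E$, the claim is Theorem 2(ii).

Let $s$ be the largest real part in $E$, so that $L$ has growth $\le s$. By Proposition 3.3.1, we may remove from $E'$ all characters of real part $>s-\frac12$. This preserves the hypothesis $E^\flat\subset\varphi(E';\sigma')$, because the real parts in $E^\flat$ lie in $[0,s-\frac12]$.

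**Suppose $s\ge1$.** Choose $\theta\in E$ of real part $s$, and put $L_1=L(E-\theta;\sigma)$. Then $\theta^\flat$ has maximal real part in $E'$, so $I(E';\sigma')=\theta^\flat\rtimes I(E'-\theta^\flat;\sigma')$. By (1.1.2), $L$ embeds in $\theta^*\rtimes L_1$. Lemma 6.2.1 and the induction hypothesis give
$$m(L,I(E';\sigma'))\ge m(L_1,I(E'-\theta^\flat;\sigma'))=1.$$

**Suppose $s=\frac12$.** Now $E'$ is empty. Write $\tau=\sigma'$. If $E$ has no pair and every element of $E^\flat$ has multiplicity one in $\varphi_\tau$, apply Lemma 6.3.2. Otherwise there is $\theta=\chi\nu^{1/2}\in E$ such that one of the following holds:

(a) $\theta$ belongs to a pair $\{\theta,\theta_2\}$ of $E$;

(b) $E$ has no pair, and $\theta^\flat$ has multiplicity at least $2$ in $\varphi_\tau$.

In both cases $\varphi_\tau$ contains $\theta^\flat+(\theta^\flat)^*$. By (1.4.5), $\tau$ is a summand of $\theta^\flat\rtimes\tau_1$, with $\tau_1$ irreducible tempered. By Proposition 3.3.1 and the multiplicity one theorem,
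$$1=m(\sigma,\tau)\le m(\sigma,\theta^\flat\rtimes\tau_1)=m(\sigma,\tau_1)\le1.\tag{6.4.1}$$

In case (a), we have $(E-\theta-\theta_2)^\flat\subset\varphi_{\tau_1}$. Lemmas 6.3.1(ii) and 6.2.1, Proposition 3.3.1 and the induction hypothesis give
$$m(L,\theta^\flat\rtimes\tau_1)\ge m(\theta_2\rtimes L_2,\tau_1)=m(L_2,\tau_1)=1.$$

In case (b), we have $(E-\theta)^\flat\subset\varphi_{\tau_1}$, because the elements of $E$ are distinct and satisfy $\chi=\chi^*$. With $L_1=L(E-\theta;\sigma)$, the embedding $L\subset\theta^*\rtimes L_1$ gives in the same way
$$m(L,\theta^\flat\rtimes\tau_1)\ge m(L_1,\tau_1)=1.$$

In either case, some irreducible summand $\tau''$ of $\theta^\flat\rtimes\tau_1$ has $m(L,\tau'')\ne0$. By Theorem 2(ii), $m(\sigma,\tau'')\neq0$. By (6.4.1), $\tau$ is the only summand with this property. Hence $m(L,\tau)\neq0$. This proves Proposition 6.1.1, and with it Theorem 1. ∎
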